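# Mixing polygon exchange transformations and Veech 1969 type extensions in higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for $k\ge 2$, the first return map of almost every rotation of the $k$-torus to a given polyhedral set is mixing of all orders, unless that set is a union of parallel strips. Thus Katok's theorem, that interval exchanges are never mixing, fails already for exchanges of rectangles. We give a necessary and sufficient condition on a step function for the towers or special flows built under it to be mixing for almost every rotation. We deduce decay of correlations for the higher-dimensional Veech 1969 extensions, and we build right-angled polyhedra in $\mathbb R^3$ with a mixing directional billiard flow.

&nbsp;

A rotation of the circle and an interval define two classical interval exchange transformations. One is the first return map to the interval. The other is the extension of W.A. Veech [16], which counts the visits to the interval modulo $2$; its minimality and unique ergodicity, and those of its generalizations, are studied by K.D. Merrill [13] and by S. Ferenczi and P. Hubert [6]. None of these systems is mixing. Indeed, A. Katok [12] proved in 1980 that no interval exchange is mixing, and neither is any special flow built over one under a function of bounded variation. In particular, no directional billiard flow in a rational polygon is mixing. For three intervals, P. Berk [2] has recently strengthened this to spectral disjointness from all mixing systems.

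The same constructions on a torus of higher dimension give exchanges of rectangles, introduced by H. Haller [10], or more generally of polygons and polytopes. These have zero entropy [9, 3], but little is known of their finer ergodic properties. As far as we know, it was not known whether one of them can be mixing.

The closest results are the following. N. Friedman and D. Ornstein [8] showed that every ergodic transformation induces a mixing one on suitable measurable sets, which come from an infinite construction. Mixing special flows over some rotations of the $2$-torus were built by B. Fayad [5] under analytic functions, and by K. Frączek and M. Lemańczyk [7] under piecewise smooth ones. Both use specially chosen rotations and the stretching produced by the derivative of the roof, which for a step function is zero. The size of the ergodic sums of a box over a typical rotation is known from J. Beck [1], and their limit law from D. Dolgopyat and B. Fayad [4]. For mixing we need information on these sums at the scale of one unit, for a fixed rotation and at every large time.

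We show that in dimension at least two, mixing is the rule for these constructions. For **every** polygon, and every polyhedral set which is not a union of parallel strips, the first return map of **almost every** rotation is mixing of all orders (Theorem 2 below). For towers and special flows under an arbitrary step function, we prove that the two obvious obstructions to typical mixing are the only ones (Theorem 3). We then show that the Veech 1969 type extensions are typically mixing on the orthogonal complement of the rotation (Theorem 11). Finally, Katok's theorem on billiards does not extend to rational polyhedra: a box with a cube attached to it has, for almost all dimensions, a mixing directional flow (Theorem 12).

The proof uses no renormalization. An entropy count gives many scales at which the local distribution of an ergodic sum is almost constant in space; this way of choosing a scale is borrowed from M. Hochman [11] and T. Tao [15]. At such a scale, moving along the orbit adds isolated jumps to the sum, which forces the distribution to be almost invariant by a translation. Passing from an extra invariance to independence is in the spirit of M. Ratner [14], and the use of isolated jumps in Lemma 10 is classical in dimension one [16, 13].

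## 1. Definitions

### 1.1. Step functions

Throughout, $k\ge2$, $\mathbb T^k=\mathbb R^k/\mathbb Z^k$, and $Rx=x+\alpha$. We always suppose that $R$ is minimal, which holds for almost every $\alpha$. An integral without a specified domain is taken on $\mathbb T^k$ for the Lebesgue measure.

**Definition 1.** A *step function* is a function $\varphi:\mathbb T^k\to\mathbb R$ which is constant on the interior of each cell of a finite partition of $[0,1]^k$ into convex polytopes. A set is *polyhedral* if its indicator is a step function. A *flat piece* is the image in $\mathbb T^k$ of a compact convex polytope of dimension $k-1$.

A *wall* of $\varphi$ is a small closed $(k-1)$-dimensional disc $W$, with a unit normal $\nu$, such that in a neighbourhood of $W$ the function $\varphi$ takes two different constant values on the two sides of the hyperplane of $W$. The *jump* of the wall is the increase of $\varphi$ when $W$ is crossed in the direction $\nu$.

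We say that $\varphi$ is *one-dimensional* if all its walls are parallel.

If all the walls are parallel to a hyperplane, the distributional derivatives of $\varphi$ along that hyperplane vanish, so $\varphi$ is invariant by its closure in $\mathbb T^k$. Hence $\varphi$ is one-dimensional if and only if $\varphi(x)=\psi(m\cdot x)$ almost everywhere, for some nonzero $m\in\mathbb Z^k$ and some step function $\psi$ on the circle. When $\varphi=1_P$, we then say that $P$ is a *union of parallel strips*.

We put $S_n(x)=\sum_{0\le l<n}\varphi(x+l\alpha)$, extended to negative $n$ by the cocycle identity.

### 1.2. Induced maps, towers and flows

**Definition 2.** Let $\Gamma$ be $\mathbb Z$ or $\mathbb R$, and let $\varphi\ge0$ be a step function with values in $\Gamma$ and positive integral. The set
$$X=\{(x,s)\in\mathbb T^k\times\Gamma:\ 0\le s<\varphi(x)\}$$
is a fundamental domain for the map $(x,s)\mapsto(x+\alpha,s-\varphi(x))$. The translations $(x,s)\mapsto(x,s+t)$ define on $X$ an action $(T^t)_{t\in\Gamma}$, the *special system* of $(\alpha,\varphi)$. It preserves the normalized product measure $\mu$, for which it is ergodic.

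For $\Gamma=\mathbb R$ this is the special flow under $\varphi$. For $\Gamma=\mathbb Z$ and $\varphi=1_P$, the map $T^1$ is the first return map $R_P$ of $R$ to $P$. The return time is bounded by minimality, so $R_P$ cuts $P$ into finitely many polytopes and rearranges them by translations. If $P$ is a rectangle with sides parallel to the axes of $\mathbb T^2$, then $R_P$ is a rectangle exchange transformation.

A system is *mixing of all orders* if, for every $p\geq1$ and all bounded $f_0,\dots,f_p$,
$$\int_X\prod_{r=0}^pf_r\circ T^{t_r}\,d\mu\longrightarrow\prod_{r=0}^p\int_X f_r\,d\mu$$
when all the $t_{r+1}-t_r$ tend to $+\infty$. Mixing is the case $p=1$.

### 1.3. Admissible families

For billiards we need to let the step function move with $\alpha$. For everything else, the reader may suppose that $\varphi$ is fixed and that all the $c_i$ below are zero. We write $A\ll B$ for $A\le CB$, where $C$ depends only on the family and on the order $p$, unless otherwise stated.

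**Definition 3.** Let $\Omega\subset\mathbb R^k$ be open and bounded. A family of step functions $(\varphi_\alpha)_{\alpha\in\Omega}$, with values in a fixed finite set, is *admissible* if the following hold.

* **(A1)** There are flat pieces $F_1,\dots,F_q$ and real numbers $c_1,\dots,c_q$, no difference $c_i-c_{i'}$ being a nonzero integer, such that $\varphi_\alpha$ is locally constant outside $\partial_\alpha=\bigcup_i(F_i+c_i\alpha)$.
* **(A2)** There are discs $W_1\subset F_1$ and $W_2\subset F_2$, with linearly independent normals $\nu_1,\nu_2$, such that $W_i+c_i\alpha$ is a wall of $\varphi_\alpha$. Its jump $a_i$, and the size of the neighbourhood in Definition 1, do not depend on $\alpha$.
* **(A3)** There is a function $w$ on $\mathbb Z^k$, with $\sum_{|m|\le Y}w(m)\ll(\log Y)^k$ for $Y\geq2$, such that $|\hat\psi(m)|\le w(m)$ whenever $\psi$ is the indicator of a level set of some $\varphi_\alpha$.

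For such a family, $S_n$ denotes the ergodic sum of $\varphi_\alpha$ over the rotation by the same $\alpha$.

**Lemma 1.** *A fixed step function which is not one-dimensional forms an admissible family on $\Omega=\,]0,1[^k$. We can take for $a_1,a_2$ the jumps of any two non-parallel walls.*

**Proof.** We take for the $F_i$ the facets of the cells, and $c_i=0$. Then (A1) holds, and so does (A2) after shrinking the two walls.

It is enough to check (A3) for one convex polytope. Let $F$ be one of its faces, of dimension $d$ and direction $E$, and put $I_F(\xi)=\int_Fe^{-2\pi i\xi\cdot x}dx$. We claim that
$$|I_F(\xi)|\ll\sum\prod_{i=1}^d(1+|\xi\cdot e_i|)^{-1},$$
the sum being on finitely many orthonormal bases $(e_i)$ of $E$. This is clear if the projection $\xi_E$ of $\xi$ on $E$ has norm at most $1$. Otherwise, the divergence theorem bounds $|I_F(\xi)|$ by $|\xi_E|^{-1}\sum_{F'}|I_{F'}(\xi)|$, where $F'$ runs over the facets of $F$. The claim follows by induction, completing the bases for $F'$ by the normal to $F'$ in $E$.

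For $d=k$, comparison with an integral shows that the sum of each product over the integer points $|m|\le Y$ is $\ll(\log Y)^k$. ∎

## 2. Mixing

### 2.1. The results

This section is devoted to the two following theorems.

**Theorem 2.** *Let $P\subset\mathbb T^k$, $k\ge2$, be a polyhedral set which is not a union of parallel strips. For almost every $\alpha$, the first return map $R_P$ is mixing of all orders. Moreover, the correlations of Lipschitz functions at time $t$ are $O((\log t)^{-c})$, where $c>0$ depends only on $k$.*

**Theorem 3.** *Let $\varphi$ and $\Gamma$ be as in Definition 2.*

* *If $\varphi$ is one-dimensional, or if its values lie in a proper closed subgroup of $\Gamma$, the special system is not mixing for any $\alpha$.*
* *In all other cases, it is mixing of all orders for almost every $\alpha$.*

Both come from a statement on the local distribution of ergodic sums. For a finitely supported signed measure $M$ on $\mathbb R^p$, we denote by $\|M\|$ its $\ell^1$ norm and by $\tau_dM$ its translate by the vector $d$.

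**Proposition 4.** *Let $(\varphi_\alpha)$ be admissible and $p\ge1$. There is a finite set $D\subset\mathbb R^p$, whose elements have their coordinates in the group generated by the values of the family and their last coordinate in $\{-a_1,-a_2\}$, such that the following holds for almost every $\alpha\in\Omega$.*

*For all large $n$ and all $0\le n_1\le\dots\le n_p=n$, put $V=(S_{n_1},\dots,S_{n_p})$. Then there exists $0<\rho\le n^{-1/20}$ such that the law $M_x$ of $V(x+v)$, for $v$ uniform in $[0,\rho]^k$, satisfies*
$$\int\min_{d\in D}\|\tau_dM_x-M_x\|\,dx\ll(\log n)^{-1/140}.$$

We fix an admissible family and prove this proposition in Sections 2.2 to 2.4.

### 2.2. Moment estimates

By (A1), the $\delta$-neighbourhood of $\partial_\alpha$ has measure $\ll\delta$. If $\delta\le h\le1$, it fills a proportion $\ll\delta/h$ of any cube of side $h$.

The first lemma is a crude form of the classical discrepancy bounds.

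**Lemma 5.** *For almost every $\alpha\in\Omega$, all large $n$, all $0\le l\le n$, and every indicator $\psi$ of a level set of $\varphi_\alpha$, the ergodic sum of $\psi$ of length $l$ has standard deviation at most $(\log n)^{k+3}$.*

**Proof.** We have $\|\psi(\cdot+u)-\psi\|_2^2\ll|u|$. Averaging on $|u|\le1/Y$ and using Parseval's identity, we get $\sum_{|m|>Y}|\hat\psi(m)|^2\ll1/Y$. Hence, for $l\le Y$, the standard deviation is at most
$$\sum_{0<|m|\le Y^2}w(m)\min\big(Y,\ \operatorname{dist}(m\cdot\alpha,\mathbb Z)^{-1}\big)+O(1).$$
The integral of this expression over $\Omega$ is $\ll(\log Y)^{k+1}$. Thus it exceeds $(\log Y)^{k+5/2}$ on a set of measure $\ll(\log Y)^{-3/2}$. We conclude by the Borel–Cantelli lemma, with $Y$ running over the powers of $2$. ∎

For an integer $j\geq1$, a small $\delta>0$ and $i=1,2$, we define
$$\Lambda_{j,\delta}(x)=\#\{0\le l<j:\ \operatorname{dist}(x+l\alpha,\partial_\alpha)\le\delta\},$$
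$$U^i_{j,\delta}(x)=\#\{0\le l<j:\ x+l\alpha+t\nu_i\in W_i+c_i\alpha\ \text{ for some }0<t<\delta\}.$$
Thus $U^i_{j,\delta}\le\Lambda_{j,\delta}$. Also $\int U^i_{j,\delta}=\kappa_ij\delta$, where $\kappa_i$ is the $(k-1)$-dimensional volume of $W_i$.

Let $\Delta$ be the finite set of differences of two values of the family. For almost every $x$,
$$S_j(x+\delta\nu_i)-S_j(x)\quad\begin{cases}=0&\text{if }\Lambda_{j,\delta}(x)=0,\\ \in\Delta&\text{if }\Lambda_{j,\delta}(x)\le1,\\ =a_i&\text{if }\Lambda_{j,\delta}(x)=U^i_{j,\delta}(x)=1.\end{cases}\tag{1}$$

**Lemma 6.** *We have $\int\Lambda_{j,\delta}\ll j\delta$ and*
$$\int_\Omega\int\Lambda_{j,\delta}(\Lambda_{j,\delta}-1)\,dx\,d\alpha\ll(j\delta)^2.$$
*For $\delta\le h\le 1$, let $\bar U^i(x)$ be the average of $U^i_{j,\delta}$ on $x+[0,h]^k$. Its variance in $x$ satisfies*
$$\int_\Omega\operatorname{Var}(\bar U^i)\,d\alpha\ll j\delta^2/h.$$

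**Proof.** The first bound is clear.

Let $F_i^\delta$ be the $\delta$-neighbourhood of $F_i$, and let $l\ne0$. By (A1), the number $c_{i'}-c_i-l$ is bounded away from $0$. So the image of the Lebesgue measure of $\Omega$ by $\alpha\mapsto(c_{i'}-c_i-l)\alpha$ has a density on $\mathbb T^k$ which is bounded independently of $l$. It follows that
$$\int_\Omega\operatorname{Leb}\big((F_i^\delta+c_i\alpha)\cap(F_{i'}^\delta+c_{i'}\alpha-l\alpha)\big)\,d\alpha\ll\delta^2.$$
Summing on $i$, $i'$ and the pairs of distinct times gives the second bound.

Finally, $\bar U^i(x+c_i\alpha)=\sum_{l<j}g(x+l\alpha)$, where $g$ does not depend on $\alpha$, $0\le g\ll\delta/h$, and $\int g=\kappa_i\delta$. When $(x,\alpha)$ is uniform in $\mathbb T^k\times\mathbb T^k$, the points $x+l\alpha$ are uniform and pairwise independent. Hence the mean of the variance is $j\operatorname{Var}(g)\ll j\delta^2/h$. As $\Omega$ is bounded, this gives the last bound. ∎

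### 2.3. Separating scales

Given a large integer $n$, let $K$ be the power of $2$ such that $K^{70}\le\log n<(2K)^{70}$, and put
$$\theta=K^{-16},\qquad B=\frac{\log n}{\log(1/\theta)}.$$
Thus $\theta^B=1/n$, while $1/\theta$ and $2^B$ are $n^{o(1)}$.

A *scale* is an integer $b\in[B/20,\,19B/20]$. To a scale we associate
$$h=\theta^b,\qquad j=K/h,\qquad \Lambda=\Lambda_{j,\theta h},\qquad U^i=U^i_{j,\theta h},$$
and the averages $\bar U^i$ of $U^i$ on cubes of side $h$. Note that $h\le n^{-1/20}$ and $j\le Kn^{19/20}$.

**Definition 4.** The scale $b$ is *regular* for $\alpha$ if
$$\int\Lambda_{j,10kh}^2\le K^3,\qquad\int\Lambda(\Lambda-1)\le\theta,\qquad\operatorname{Var}(\bar U^i)\le K^{3/2}\theta^2\quad(i=1,2).\tag{2}$$
It is *separating* for $(\alpha,n)$ if, for at least one $i\in\{1,2\}$,
$$\int U^i(x)\,\Lambda(x+n\alpha)\,dx\le\theta.\tag{3}$$

Regularity depends on $n$ only through $K$. As $\int U^i=\kappa_iK\theta$, condition (3) says that few of the jumps of $S_j$ coming from $W_i$ are close to a jump of $S_j(\cdot+n\alpha)$.

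The next lemma is the only place where we need two non-parallel walls.

**Lemma 7.** *Let $n$ be large and let $b$ be a scale. Cut a cube $\mathcal C\subset\mathbb R^k$ of side $h/n$ into $\theta^{-k}$ equal subcubes. The proportion of subcubes containing some $\alpha\in\Omega$ for which $b$ is regular but not separating is at most $\theta^{3/2}$.*

**Proof.** We may suppose that $b$ is regular for some $\alpha_0\in\mathcal C\cap\Omega$. We denote by $\Lambda^0_\delta$ the function $\Lambda_{j,\delta}$ computed at $\alpha_0$. For $\alpha\in\mathcal C$, $0\le l<j$ and all $i$, the bound on $j$ gives
$$|(l-c_i)(\alpha-\alpha_0)|\le\theta h.\tag{4}$$
In particular, the function $\Lambda$ computed at $\alpha$ is at most $\Lambda^0_{2\theta h}$.

For $i=1,2$, we thicken the disc $W_i+c_i\alpha_0$ by $3kh$ along its hyperplane and by $3k\theta h$ on each side of it. Let $\tilde U^i(x)$ be the number of $0\le l<j$ such that $x+l\alpha_0$ lies in the resulting slab. For $|t|\le\sqrt k\,h$ we put
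$$g_i(t)=\int\tilde U^i(x-t\nu_i)\,\Lambda^0_{2\theta h}(x+n\alpha_0)\,dx.$$

Let $\alpha\in\Omega$ and $\alpha'$ be in the same subcube. Put $z=n(\alpha-\alpha_0)$ and $t_i=n(\alpha'-\alpha_0)\cdot\nu_i$. The vector $z-t_i\nu_i$ has a tangential part of norm at most $\sqrt k\,h$ and a normal part of norm at most $\sqrt k\,\theta h$. By (4), the function $U^i$ computed at $\alpha$ satisfies $U^i(x-z)\le\tilde U^i(x-t_i\nu_i)$. Therefore
$$\int U^i(x)\Lambda(x+n\alpha)\,dx=\int U^i(x-z)\Lambda(x+n\alpha_0)\,dx\le g_i(t_i).\tag{5}$$

We now bound the integral of $g_i$. Each slab has thickness $6k\theta h$, so
$$\int_{|t|\le\sqrt kh}g_i(t)\,dt\ll\theta h\int\Lambda^0_{7kh}(x)\,\Lambda^0_{2\theta h}(x+n\alpha_0)\,dx.$$
Cut $\mathbb T^k$ into cubes of side $h$, and let $y$ be any point of one of them. On this cube, the first factor is at most $\Lambda^0_{10kh}(y)$, and the average of the second factor is $\ll\theta\Lambda^0_{10kh}(y+n\alpha_0)$. We integrate in $y$, then use the Cauchy–Schwarz inequality and (2). This gives
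$$\int_{|t|\le\sqrt kh} g_i(t)\,dt\ll\theta^2K^3h.$$
Hence the set $\{g_i>\theta\}$ has length $\ll\theta K^3h$.

Suppose a subcube contains an $\alpha$ for which $b$ is not separating. By (5), every $\alpha'$ of this subcube satisfies $n(\alpha'-\alpha_0)\cdot\nu_i\in\{g_i>\theta\}$ for **both** $i=1$ and $i=2$. As $\nu_1$ and $\nu_2$ are linearly independent, such $\alpha'$ fill a proportion $\ll(\theta K^3)^2=K^{-26}$ of $\mathcal C$. For large $n$ this is less than $K^{-24}=\theta^{3/2}$. ∎

**Lemma 8.** *For almost every $\alpha\in\Omega$ and all large $n$, at least $B/10$ scales are regular and separating.*

**Proof.** By Lemma 6, the integrals over $\Omega$ of the three quantities in (2) are respectively $\ll K^2$, $\ll K^2\theta^2$ and $\ll K\theta^2$. So a given $b$ fails to be regular on a set of measure $\ll K^{-1/2}$.

For all the $n$ corresponding to a given $K$, the number $B$ lies between $B_K=K^{70}/(16\log K)$ and $2^{70}B_K$. By Markov's inequality, the $\alpha$ for which more than $B_K/100$ integers $b\in[B_K/20,\,2^{70}B_K]$ are not regular form a set of measure $\ll K^{-1/2}$. This is summable over the powers of $2$. Thus, for almost every $\alpha$ and all large $n$, at most $B/100$ scales are not regular.

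Now fix $n$, and consider the nested grids of $\mathbb R^k$ whose cubes of level $b$ have side $\theta^b/n$. Let $\mathcal E_b$ be the union of the cubes of level $b+1$ which contain an $\alpha\in\Omega$ for which $b$ is regular but not separating. By Lemma 7, $\mathcal E_b$ fills a proportion at most $\theta^{3/2}$ of each cube of level $b$. So the intersection of $r$ of these sets has measure $\ll\theta^{3r/2}$. The $\alpha$ which belong to at least $3B/4$ of them therefore form a set of measure
$$\ll2^B\theta^{9B/8}=n^{-9/8+o(1)}.$$

This is summable in $n$. For almost every $\alpha$ and all large $n$, the number of regular separating scales is then at least
$$\frac{9B}{10}-1-\frac B{100}-\frac{3B}4\ge \frac B{10}.\qquad∎$$

**Remark 1.** With only one direction of walls, the argument of Lemma 7 cannot give a proportion smaller than $\theta$. The last estimate is then no better than $1/n$, and the series diverges. On the circle there are indeed infinitely many exceptional times, such as the denominators of the convergents of $\alpha$.

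### 2.4. The entropy argument

**Proof of Proposition 4.** We take
$$D=\{d\in(\Delta-\Delta)^p:\ d_p\in\{-a_1,-a_2\}\}.$$
Let $\alpha$ satisfy Lemmas 5 and 8, and let $n$ be large.

**First step: choice of a scale.** For an integer $b\ge0$, let $M^b_x$ be the law of $V(x+v)$ for $v$ uniform in $[0,\theta^b]^k$. Let $E(b)$ be the integral in $x$ of its Shannon entropy.

If $b<b'$, the cube $[0,\theta^b]^k$ is a union of translates of $[0,\theta^{b'}]^k$. Thus $M_x^b$ is the average of the $M^{b'}_{x+v}$ over a finite set of vectors $v$. The average relative entropy of these measures with respect to their mean is the entropy of the mean minus the average entropy. Pinsker's inequality then gives
$$\operatorname*{avg}_v\int\|M^{b'}_{x+v}-M^b_x\|^2\,dx\le2\big(E(b)-E(b')\big).\tag{6}$$
In particular $E$ is nonincreasing.

The vector $V$ is determined by a bounded number of integer random variables, namely the numbers of visits to each level set before each time $n_r$. An integer random variable with standard deviation $\sigma$ has entropy at most $\log(1+\sigma)+O(1)$. By Lemma 5,
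$$E(0)\ll\log\log n\ll\log K.$$

The differences $E(b-2)-E(b+3)$ have sum at most $5E(0)$. By Lemma 8, there is a regular separating scale $b$ for which this difference is $\ll(\log K)^2K^{-70}$, and hence at most $K^{-64}=\theta^4$. We fix this scale, with its $h$ and $j$, and put
$$\rho=\theta^3h,\qquad M_x=M_x^{b+3}.$$

Let $|u|\le\sqrt k\,h$. Two cubes of side $h\theta^{-2}$ which differ by the translation $u$ almost coincide, so $\|M^{b-2}_{x+u}-M^{b-2}_x\|\ll\theta^2$. We compare $M_{x+v}$ with $M^{b-2}_x$, and $M_{x+u+v}$ with $M^{b-2}_{x+u}$, by (6). After integrating in $x$ and averaging in $v$, we get
$$\int\|M_{x+u}-M_x\|\,dx\ll\theta^2\qquad\text{for all }|u|\le\sqrt k\,h.\tag{7}$$

**Second step: moving along the orbit.** By the cocycle identity,
$$V(x+j\alpha)=V(x)+\Psi(x),\qquad\text{where }\ \Psi_r(x)=S_j(x+n_r\alpha)-S_j(x).$$
The function $\Psi$ involves only $(p+1)j$ translates of $\varphi_\alpha$. So it is constant on $x+[0,\rho]^k$, except for $x$ in a set of measure $\ll j\rho\le\theta^2$. Outside this set,
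$$M_{x+j\alpha}=\tau_{\Psi(x)}M_x.\tag{8}$$

Let $i$ be an index satisfying (3). We put
$$u=\theta h\nu_i,\qquad Z=\{x:\ \Psi(x+u)-\Psi(x)\in D\},\qquad\varepsilon(x)=\min_{d\in D}\|\tau_dM_x-M_x\|.$$
Suppose that $x\in Z$ and that (8) holds at $x$ and at $x+u$. With $d=\Psi(x+u)-\Psi(x)$, we have
$$\varepsilon(x)\le\|M_{x+u}-M_x\|+\|\tau_dM_{x+u}-M_x\|=\|M_{x+u}-M_x\|+\|M_{x+j\alpha+u}-M_{x+j\alpha}\|.$$
Thus (7) gives
$$\int_Z\varepsilon(x)\,dx\ll\theta^2.\tag{9}$$

**Third step: $Z$ is present in most cubes of side $h$.** With $n_0=0$, let
$$Q(x)=\sum_{r=0}^p\big(\Lambda(\Lambda-1)\big)(x+n_r\alpha)+U^i(x)\Lambda(x+n\alpha).$$
By (2) and (3), $\int Q\le(p+2)\theta$. We claim that, almost everywhere,
$$1_Z\ge U^i-Q.$$

If $\Lambda(x)\ge2$, then $Q(x)\ge\Lambda(x)\ge U^i(x)$. So the right side can be positive only when $U^i(x)=\Lambda(x)=1$ and $Q(x)=0$, and it is then equal to $1$. In that case $\Lambda(x+n_r\alpha)\le1$ for all $r$, and $\Lambda(x+n\alpha)=0$. By (1), the increment of $S_j$ along $u$ is $a_i$ at $x$, belongs to $\Delta$ at each $x+n_r\alpha$, and is $0$ at $x+n\alpha$. Hence $x\in Z$, which proves the claim.

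The function $\bar U^i$ has mean $\kappa_iK\theta$. By (2) and Chebyshev's inequality, it is at least $\kappa_iK\theta/2$ outside a set of measure $\ll K^{-1/2}$. By Markov's inequality, the average of $Q$ on $x+[0,h]^k$ is at most $\kappa_iK\theta/4$ outside a set of measure $\ll K^{-1}$. Thus there is a set $G$, with complement of measure $\ll K^{-1/2}$, such that for $x\in G$ the set $Z$ fills a proportion at least $\kappa_iK\theta/4\ge\theta$ of $x+[0,h]^k$.

**Conclusion.** We always have $\varepsilon(x)\le\varepsilon(x+v)+2\|M_{x+v}-M_x\|$. For $x\in G$ it follows that
$$\theta\,\varepsilon(x)\le\operatorname*{avg}_{v\in[0,h]^k}\Big((1_Z\varepsilon)(x+v)+2\|M_{x+v}-M_x\|\Big).$$
By (7) and (9), $\int_G\varepsilon\ll\theta$. As $\varepsilon\le2$, we get $\int\varepsilon\ll K^{-1/2}\ll(\log n)^{-1/140}$. ∎

### 2.5. From ergodic sums to mixing

**Lemma 9.** *Let $(\varphi_\alpha)$ be an admissible family of nonnegative functions with values in $\Gamma$. For almost every $\alpha\in\Omega$, if $T^{a_1}$ and $T^{a_2}$ are ergodic, then the special system of $(\alpha,\varphi_\alpha)$ is mixing of all orders.*

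**Proof.** We fix an $\alpha$ satisfying Lemma 5, and Proposition 4 for every $p$, and we write $\varphi=\varphi_\alpha$. In this proof, the constants may also depend on $\alpha$ and on the test functions.

Let $f_0,\dots,f_p$ be restrictions to $X$ of real Lipschitz functions on $\mathbb T^k\times\mathbb R$. We extend them from $X$ to $\mathbb T^k\times\Gamma$ by the rule $f(x,s)=f(x+l\alpha,s-S_l(x))$. Let $0=t_0<t_1<\dots<t_p$, and put $n_r=\lfloor t_r/\int\varphi\rfloor$ and $n=n_p$. We take $V$, $\rho$ and $M_x$ from Proposition 4.

For $s\in\Gamma$ with $0\le s<\max\varphi$, and $z\in\Gamma^p$, put
$$g_s(x)=f_0(x,s)\,1_{s<\varphi(x)},\qquad\Phi_s(x,z)=\prod_{r=1}^pf_r(x+n_r\alpha,\ s+t_r-z_r).$$
Up to normalization, the correlation $\int_X\prod_rf_r\circ T^{t_r}d\mu$ is the integral in $s$ of
$$J_s=\int g_s(x)\,\Phi_s(x,V(x))\,dx.$$

Consider pairs $(x,v)\in\mathbb T^k\times[0,\rho]^k$. Outside a set of probability $\ll1/\log n$, the following two properties hold for all $0\le r\le p$:

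* $|S_{n_r}(x+v)-t_r|\le(\log n)^{k+4}$, by Lemma 5;
* the points $x+(n_r+l)\alpha$, for $|l|\le(\log n)^{k+5}$, are at distance more than $\sqrt k\rho$ from $\partial_\alpha$, because $\rho\le n^{-1/20}$.

By minimality, $|S_l|\ge c|l|-C$ uniformly, for some $c>0$. So a point $(y,\sigma)$ with $|\sigma|\le2(\log n)^{k+4}$ is brought back to $X$ in at most $(\log n)^{k+5}$ steps. By the second property, $\varphi$ takes the same values along these steps for $y=x+n_r\alpha$ and for $y=x+v+n_r\alpha$. Hence, for the pairs above, all $d\in D$ and all $0\le l\le\log n$,
$$g_s(x+v)=g_s(x)+O(\rho),\qquad\Phi_s\big(x+v,V(x+v)-ld\big)=\Phi_s\big(x,V(x+v)-ld\big)+O(\rho).\tag{10}$$

Replacing $x$ by $x+v$ in $J_s$ and averaging in $v$, we get
$$J_s=\int g_s(x)\sum_zM_x(z)\,\Phi_s(x,z)\,dx+O(1/\log n).$$
Let $d(x)\in D$ realize the minimum in Proposition 4, and let $L\le\log n$ be a positive integer.1. We replace $\Phi_s(x,z)$ by $\frac1L\sum_{l<L}\Phi_s(x,z-ld(x))$. By Proposition 4, the error is $\ll L(\log n)^{-1/140}$.
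2. We bound the absolute value of this average by the sum over all $d\in D$ of the corresponding absolute values.
3. We use (10) in the other direction and integrate in $s$.

The factors with $d_r=0$ are bounded and do not depend on $l$, so we obtain
$$\Big|\int_X\prod_{r=0}^pf_r\circ T^{t_r}d\mu\Big|\ll\sum_{d\in D}\Big\|\frac1L\sum_{l<L}\ \prod_{r:\,d_r\ne0}f_r\circ T^{t_r+ld_r}\Big\|_{L^2(\mu)}+\frac{L}{(\log n)^{1/140}}.\tag{11}$$
The products on the right are not empty, because $d_p\neq0$.

We now argue by induction on $p$. By density and the induction hypothesis, it is enough to show that the left side of (11) tends to $0$ when all the $f_r$ have mean zero.

The square of each norm in (11) expands into correlations which involve at most the $p$ times $t_1,\dots,t_p$. When $L$ is fixed and the gaps tend to infinity, the induction hypothesis shows that it tends to
$$\frac1{L^2}\sum_{l,l'<L}\ \prod_{r:\,d_r\ne0}\big\langle f_r\circ T^{(l-l')d_r},f_r\big\rangle.$$
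For $p=1$ this is an equality and needs no hypothesis.

The last expression tends to $0$ as $L\to\infty$. For $p=1$, this follows from the mean ergodic theorem for $T^{a_1}$ and $T^{a_2}$. For $p\ge2$, it follows from the case $p=1$. ∎

**End of proof of Theorem 2.** The function $1_P$ is admissible by Lemma 1, and its jumps are $\pm1$. As $R_P$ is ergodic, Lemma 9 shows that it is mixing of all orders.

For the rate, we may suppose that $\operatorname{dist}(m\cdot\alpha,\mathbb Z)\ge c_\alpha|m|^{-k-1}$ for all $m\neq0$. Then the ergodic averages of Lipschitz functions under $R$ converge uniformly at a polynomial speed, by approximation with Fejér sums.

If $f$ is Lipschitz, $f1_P$ lies between two functions with Lipschitz constant $O(1/\delta)$ whose integrals differ by $O(\delta)$. So its averages also converge uniformly at a polynomial speed. A sum of $f$ on $L$ iterates of $R_P$ is a sum of $f1_P$ on a comparable number of iterates of $R$. Thus, for $p=1$ and $f_1$ of mean zero, the norms in (11) are $O(L^{-c'})$, with $c'>0$ depending only on $k$. We take $L=\lfloor(\log n)^{1/280}\rfloor$. ∎

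For Theorem 3 it remains to check the hypothesis of Lemma 9. We use the following standard fact. If $T^a$ is not ergodic, the special system has a nontrivial eigenvalue, that is, a nontrivial character $\chi$ of $\Gamma$, with $\chi(a)=1$. Lifted to $\mathbb T^k\times\Gamma$, an eigenfunction has the form $\chi(s)\psi(x)$ with $|\psi|=1$, and its invariance means that
$$\chi(\varphi(x))=\psi(x+\alpha)/\psi(x)\quad\text{almost everywhere.}\tag{12}$$

**Lemma 10.** *Let $\varphi$ be a fixed step function with values in $\Gamma$, and let $\chi$ be a character of $\Gamma$ such that $\chi\circ\varphi$ is not almost everywhere equal to $1$. For almost every $\alpha$, equation (12) has no measurable solution of modulus one.*

**Proof.** If $\chi\circ\varphi$ is a constant different from $1$, equation (12) says that this constant is $e^{2\pi im\cdot\alpha}$ for some $m\ne0$. This happens only for a null set of $\alpha$.

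Otherwise $\varphi$ has a wall whose jump $a$ satisfies $\chi(a)\ne1$. Let $\nu$ be its normal and $\kappa$ its volume; we can apply (1) and Lemma 6 to this wall. Fix a small $\eta>0$ and put $\delta=\eta/j$. By (1), the set where $S_j(x+\delta\nu)-S_j(x)=a$ has measure at least $\kappa\eta-q_j(\alpha)$, where
$$q_j(\alpha)=\int\Lambda_{j,\delta}(\Lambda_{j,\delta}-1).$$

Suppose (12) has a solution $\psi$. Since $\psi(\cdot+\delta\nu)/\psi$ tends to $1$ in measure as $j\to\infty$, so does $\chi(S_j(\cdot+\delta\nu)-S_j)$. Therefore $\liminf_jq_j(\alpha)\ge\kappa\eta$.

By Lemma 6 and Fatou's lemma, the $\alpha$ with this last property form a set of measure $\ll\eta$. We let $\eta$ tend to $0$. ∎

**End of proof of Theorem 3.** If $\varphi$ is one-dimensional, the special system has as a factor a special system under a step function over a rotation of the circle. This is an interval exchange, or a special flow over an interval exchange under a step function. It is not mixing, by Katok's theorem [12].

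If the values of $\varphi$ lie in a proper closed subgroup of $\Gamma$, a nontrivial character vanishing on that subgroup gives the nonconstant eigenfunction $\chi(s)$.

In the remaining case, $\varphi$ is admissible by Lemma 1. Only countably many nontrivial characters satisfy $\chi(a_1)=1$ or $\chi(a_2)=1$, and Lemma 10 applies to each of them. So $T^{a_1}$ and $T^{a_2}$ are ergodic for almost every $\alpha$, and we conclude by Lemma 9. ∎

**Remark 2.** We cannot replace "almost every" by "every minimal" in Theorem 2. For rational $\alpha$ the map $R_P$ is periodic, and $\alpha\mapsto R_P$ is continuous in measure. The usual Baire argument then shows that $R_P$ is rigid, hence not mixing, for a dense $G_\delta$ set of $\alpha$.

## 3. Extensions and billiards

### 3.1. Veech 1969 type extensions

Let $N\ge2$ and let $\varphi$ be a step function with integer values. As in [16, 6], we define on $\mathbb T^k\times\mathbb Z/N\mathbb Z$ the map
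$$R_\varphi(x,s)=(x+\alpha,\ s+\varphi(x)).$$
It has the rotation as a factor, so it can be mixing only on the orthogonal complement of that factor.

**Theorem 11.** *Suppose that $\varphi$ has two non-parallel walls whose jumps are prime to $N$; for instance, $\varphi=1_P$ with $P$ as in Theorem 2. Then, for almost every $\alpha$, the map $R_\varphi$ is uniquely ergodic, and*
$$\langle f\circ R_\varphi^n,g\rangle\longrightarrow0$$
*for all $f,g\in L^2$ such that $\sum_sf(x,s)=0$ almost everywhere.*

**Proof.** We decompose $f$ and $g$ on the characters of $\mathbb T^k\times\mathbb Z/N\mathbb Z$. It is then enough to show that
$$\int e^{2\pi im\cdot x}\chi(S_n(x))\,dx\longrightarrow0$$
for every $m\in\mathbb Z^k$ and every nontrivial character $\chi$ of $\mathbb Z/N\mathbb Z$.

We apply Proposition 4 with $p=1$ and the two given walls. Up to $O(|m|\rho)$, the integral is bounded by $\int|\sum_zM_x(z)\chi(z)|\,dx$. For $d\in D$ we have $\chi(d)\ne1$ and
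$$|1-\chi(d)|\ \Big|\sum_zM_x(z)\chi(z)\Big|\le\|\tau_dM_x-M_x\|.$$
So the integral is $O((\log n)^{-1/140})$.

In particular the product measure is ergodic. Any invariant probability projects to the Lebesgue measure of $\mathbb T^k$. It is therefore absolutely continuous with respect to the product measure, and thus equal to it. ∎

### 3.2. A mixing billiard flow in a right-angled polyhedron

For $A_1,A_2>1$ and $H>0$, let
$$\Pi=\big([0,A_1]\times[0,A_2]\times[0,H]\big)\ \cup\ \big([0,1]\times[0,1]\times[-1,0]\big).$$
This is a box with a cubic pit in one corner of its floor. All its dihedral angles are multiples of $\pi/2$. The billiard flow in the direction $(1,1,1)$ acts on $\Pi\times\{-1,1\}^3$ and preserves the volume.

**Theorem 12.** *For every irrational $H$ and almost every $(A_1,A_2)$, the billiard flow in $\Pi$ in the direction $(1,1,1)$ is mixing of all orders.*

**Proof.** We unfold the reflections in the vertical sides of the box. Above the floor, the horizontal position and velocity are then described by a point of $\mathbb R/2A_1\mathbb Z\times\mathbb R/2A_2\mathbb Z$ which moves with velocity $(1,1)$.

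A trajectory reaching the level of the floor enters the pit when this point is in $[-1,1]^2$. It stays there for a time $2$, which is exactly the period of each horizontal coordinate inside the pit. So it comes out at the point where it entered, with the same horizontal velocity. The only effect of the pit is a delay.

We take as a section the trajectories which reach the level of the floor from above, and we rescale the torus to $\mathbb T^2$. The flow is then the special flow over the rotation by $\alpha=(H/A_1,H/A_2)$ under
$$\varphi_\alpha=2H+2\cdot1_{P_\alpha},\qquad P_\alpha=[-c\alpha_1,c\alpha_1]\times[-c\alpha_2,c\alpha_2],\qquad c=\frac1{2H}.$$

We check that this family is admissible on a small ball around each point of $]0,H[^2$.

* The boundary of $P_\alpha$ is contained in the translates of the two coordinate circles by $\pm c\alpha$. As $2c=1/H$ is not an integer, (A1) holds.
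* Short segments in the middle of two adjacent sides give (A2), with jumps $\pm2$.
* (A3) holds with $w(m)=C(1+|m_1|)^{-1}(1+|m_2|)^{-1}$.

By Lemma 9, it remains to show that $T^2$ is ergodic for almost every $\alpha$. If it is not, (12) has a solution for $\chi(s)=e^{\pi ils}$, with $l$ a nonzero integer. But $\chi\circ\varphi_\alpha$ is the constant $e^{2\pi ilH}$, which is different from $1$ because $H$ is irrational. Hence $lH-m\cdot\alpha\in\mathbb Z$ for some $m\ne0$, and this defines a null set of $\alpha$. ∎

**Remark 3.** Linear changes of the three coordinates preserve the reflection law in such polyhedra. Thus every direction with three nonzero components is a mixing direction for some union of two boxes. We do not know whether there is a fixed rational polyhedron in which almost every direction is mixing. We also leave open the spectral type of the maps of Theorem 2.
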